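# A $C^0$ counterexample to the Conley conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buhovsky, Humilière and Seyfaddini showed that in dimension at least four a Hamiltonian homeomorphism may have only one fixed point. They left open whether, on an aspherical manifold, it must still have infinitely many periodic points. We show that it need not: every closed connected symplectic manifold of dimension at least four carries a Hamiltonian homeomorphism with exactly one periodic point.

## 1. Introduction and main results

### 1.1 The Conley conjecture

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$. Our subject is the following statement.

**Conjecture (Conley).** *If $M$ is symplectically aspherical, every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.*

It was proved by Franks and Handel [FH] for surfaces, by Hingston [Hi] for tori, and by Ginzburg [Gi] in general. It also holds on many non-aspherical manifolds, including Calabi–Yau and negative monotone ones; see [GG], and [BSWX] for recent developments.

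### 1.2 The Conley conjecture and Hamiltonian homeomorphisms

On surfaces, both the Arnold and the Conley conjectures extend to Hamiltonian homeomorphisms, by work of Matsumoto [Ma] and Le Calvez [LC]. In dimension at least four, Buhovsky, Humilière and Seyfaddini [BHS1] constructed a Hamiltonian homeomorphism with a single fixed point. They singled out the Conley conjecture as the main remaining question.

Later work recovered a form of the Arnold conjecture in terms of spectral invariants [BHS2, Ka]. More recently, smooth counterexamples to the degenerate Arnold conjecture were found on certain non-aspherical manifolds [OA, Ji], some with a single fixed point [JY]. These constructions concern the fixed points of one map, and not those of its iterates. We control all iterates at once.

**Theorem 1 (Main Theorem).** *Let $(M,\omega)$ be a closed connected symplectic manifold of dimension at least $4$. There exist $f\in\mathrm{Hameo}(M,\omega)$ and $p\in M$ such that*
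$$\mathrm{Fix}(f^k)=\{p\}\qquad\text{for every }k\geq1 .$$

The statement is optimal. Every Hamiltonian homeomorphism has a fixed point, being a uniform limit of Hamiltonian diffeomorphisms, and dimension two is excluded by [Ma]. There is no hypothesis on $\pi_1(M)$ or $[\omega]$, and non-contractible periodic orbits are ruled out as well.

### 1.3 How regular can such a homeomorphism be?

The example of [BHS1] can be chosen to be smooth away from its fixed point, or to lie in every normal subgroup of the symplectic homeomorphism group that contains $\mathrm{Ham}(M,\omega)$. We claim neither property for our $f$. In particular, we do not know whether the homeomorphism of Theorem 1 can be smooth on $M\setminus\{p\}$.

### 1.4 A brief outline of the construction

The central result, Theorem 6, removes all periodic points from a simply connected invariant open set. One periodic orbit can be removed by attaching invariant rays to it and retracting them to the boundary. This costs little in the $C^0$ distance if the rays follow a path of pseudo-orbits with small jumps. The difficulty is to have such paths at smaller and smaller scales. We therefore alternate removal with a second perturbation, which turns a large family of pseudo-orbits into true orbits and so supplies the paths needed at the next scale.

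This already proves Theorem 1 when $M$ is simply connected. In general, we cut $M$ into contractible cells preserved by a Hamiltonian flow, and apply Theorem 6 to the symplectic cells in order of increasing dimension. The surviving periodic points lie in finitely many discs and vertices, and are eliminated by conjugation.

Collapsing an invariant set by a divergent sequence of conjugations is an idea of [BHS1]; for the excision of rays see also [KT]. The flexibility of symplectic discs used in Lemma 9 is in the spirit of [BO]. Moving periodic orbits along paths is familiar from Nielsen theory [Je], and the spaces of Section 3.2 are modelled on Haefliger's classifying spaces [Ha].

### 1.5 Organization of the paper

Section 2 collects the tools. Section 3.1 deduces Theorem 1 from the existence of an invariant skeleton. Section 3.2 builds the skeleton, assuming Theorem 6, which is proved in Section 3.3.

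## 2. Preliminaries from $C^0$ symplectic topology

### 2.1 Hamiltonian homeomorphisms and deformations

Following [OM], a *continuous Hamiltonian flow* is an isotopy that is the uniform limit of the flows of a uniformly convergent sequence of smooth Hamiltonians. The time-one maps form the group $\mathrm{Hameo}(M,\omega)$. The usual formulas for the Hamiltonians of products, inverses and conjugates remain valid.

The *length* of a flow is $\int\|H_t\|_\infty\,dt$, and the *track* of a point is its trajectory. A flow of finite length on $[0,\infty)$ can be reparametrized by $[0,1)$ so that $\|H_t\|_\infty\to0$. Approximating its truncations shows:

**(F)** If a continuous Hamiltonian flow on $[0,\infty)$ has finite length and converges uniformly to a homeomorphism, the limit lies in $\mathrm{Hameo}(M,\omega)$.

**Definition 2.** A *domain* is a compact metric space $(Q,d)$ with a dense open subset $\Omega$ that is a simply connected symplectic manifold of dimension at least $4$. We put $\partial Q=Q\setminus\Omega$, and require $(Q,\partial Q)$ to be locally homeomorphic to a polyhedral pair.

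A *map* of $Q$ is a homeomorphism restricting to a symplectic diffeomorphism of $\Omega$. A *deformation* of a map $f$ is a continuous path of homeomorphisms $f\theta_t$, $t\in[0,\infty]$, where $(\theta_t)_{t<\infty}$ is a smooth path of finite length in $\mathrm{Ham}_c(\Omega)$ starting at the identity. Its *size* for a metric $\rho$ is $\sup_{t,x}\rho(\theta_tx,x)$.

We use the polyhedral condition in two ways.

**(D1)** The identity of $\Omega$ is homotopic, with arbitrarily small tracks, to a map with relatively compact image. (Compose finitely many local pushes away from $\partial Q$, each much smaller than the previous one.)

**(D2)** Each point of $\partial Q$ has arbitrarily small conical neighborhoods, in which $\Omega$ is a union of open rays with finitely many components.

Deformations can be concatenated. Let $f_{i-1}\theta^i_t$ go from $f_{i-1}$ to $f_i$. Suppose the lengths and the numbers $\sup_td_{C^0}(f_{i-1}\theta_t^i,f_i)$ are summable, and $f_i$ converges to a homeomorphism. Then $f_0\theta^1_t\theta^2_{t-1}\theta^3_{t-2}\cdots$, with $\theta^i_t=\mathrm{id}$ for $t\leq0$, is a deformation to the limit, because $d_{C^0}$ is right invariant. Lengths and sizes are subadditive.

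### 2.2 Two $h$-principles

We begin with an elementary observation.

**(Z)** Let $e_t$ be a compactly supported isotopy of embeddings with $e_t^*(\iota_{\partial_te_t}\omega)=0$. It is induced by a Hamiltonian vanishing on the moving submanifold. Cutting off, we can make the length arbitrarily small and the support arbitrarily close to the moving part.

This applies to moving a point, and to sliding an arc along itself.

**Lemma 3** ([BHS1, §2.2]). *In a symplectic manifold of dimension at least $4$, let two embedded arcs agree near their ends and be homotopic, relative to the ends, by a homotopy of zero symplectic area. Then one is carried to the other by a compactly supported Hamiltonian isotopy of arbitrarily small length, stationary near the ends.*

By general position and a cut-off, the support can be made to miss any given union of curves that meets the two arcs only at their ends.

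**Lemma 4** (Gromov; [Gr, §3.4.2], [EM, §16.4]). *Let $W,V$ be symplectic manifolds of the same dimension, where $V$ need not be Hausdorff. Let $P\subset W$ be a compact polyhedron of positive codimension, and $C\subset W$ a compact, possibly empty, submanifold of codimension zero. Let $\Phi:TW\to TV$ be a fibrewise symplectic isomorphism defined near $P\cup C$, covering a map $\phi$. Assume $\Phi=d\phi$ near $C$, and that $\phi^*\omega-\omega$ is zero in $H^2(P\cup C,C;\mathbb R)$. Then $\Phi$ is homotopic, relative to $C$, to the differential of a local symplectomorphism defined near $P\cup C$.*

The cited local $h$-principle concerns Hausdorff $V$, and the general case reduces to it as follows. The graph of $\phi$ over a compact set has a Hausdorff neighborhood in $W\times V$, foliated by the fibres of the projection to $V$. The Gromov–Phillips theorem on maps transverse to a foliation [Ha, Gr] makes $\phi$ a local diffeomorphism $\phi'$ near $P\cup C$, in the given formal class. Now apply the Hausdorff case with target a neighborhood of $P\cup C$ carrying the form $\phi'^*\omega$.

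### 2.3 Limits of conjugates

**Lemma 5.** *Let $f$ be a homeomorphism of a compact metric space $Q$, and $A$ a compact invariant set. Suppose a path $h_t$, with $h_0=\mathrm{id}$, is built in stages $h_{l+t}=g_l^th_l$, $t\in[0,1]$. Suppose the isotopy $g_l^t$ has tracks of diameter at most $\delta_l\to0$, and can be supported in any prescribed neighborhood of $h_l(A)$. Put $f_t=h_tfh_t^{-1}$, and let $\Gamma_l$ be the graph of $f_l|_{h_l(A)}$. If the neighborhoods are small enough, then:*

1. *Every point of the graph of $f_t$ lies on the graph of $f$ or within $2\delta_j$ of some $\Gamma_j$.*
2. *The $h_t$ stabilize locally on $Q\setminus A$ to a homeomorphism $h$ onto $Q\setminus A_\infty$, where $A_\infty=\lim h_l(A)$.*
3. *If the limit points of the $\Gamma_l$ lie on the graph of an injective map, then $f_t$ converges uniformly to a homeomorphism. It equals that map on $A_\infty$ and $hfh^{-1}$ elsewhere.*

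*Proof.* Choose successively open sets $U_l$ shrinking to $A$, with $\overline U_{l+1}\subset U_l$. Take them so small that $(h_lx,h_lfx)$ is $\delta_l$-close to $\Gamma_l$ whenever $x$ or $fx$ lies in $U_l$. Support $g_l^t$ in $h_l(U_l)$. For $t\geq l$ we then have $h_t=h_l$ outside $U_l$, which gives (2).

Given $x$ and $t$, let $j\leq t$ be the largest integer such that $x$ or $fx$ lies in $U_j$. The pair $(h_tx,h_tfx)$ is obtained from $(h_jx,h_jfx)$ by the $j$-th isotopy alone. If there is no such $j$, the pair is $(x,fx)$. This gives (1). It also shows that every limit point of the graphs of $f_t$ lies on the graph of $hfh^{-1}$ or is a limit point of the $\Gamma_j$. Compactness gives (3). $\square$

Suppose $A$ is a finite union of arcs permuted by $f$, which are smooth and disjoint except possibly at their terminal points, and that $f$ permutes the terminal points. We can let $g_l^t$ slide the initial points forward over short segments, so that $A_\infty$ consists of the terminal points. We call this *retracting* $A$. By (Z), $h_t$ is then Hamiltonian of arbitrarily small length. Whenever $h_t$ is Hamiltonian, the path $f^{-1}f_t=(f^{-1}h_tf)h_t^{-1}$ has at most twice its length.

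## 3. Proof of Theorem 1

The main step is the following result.

**Theorem 6.** *Let $f$ be a map of a domain $Q$. Suppose $f$ fixes a point $p\in\partial Q$ and preserves one of the local components of $\Omega$ at $p$. Then there is a deformation of arbitrarily small length from $f$ to a homeomorphism with no periodic point in $\Omega$.*

If $M$ is simply connected, Theorem 1 follows from (F) by taking $Q=M$ and $\Omega=M\setminus\{p\}$.

For the general case we need a two-dimensional model. A smooth function on a symplectic surface is a *checkerboard function* if:

- its zero set is a graph whose vertices are nondegenerate saddles;
- each complementary region is an open disc with a vertex on its boundary and a single critical point;
- in each region, the periods of the closed orbits increase strictly towards the boundary.

Near the boundary of a region, the period at energy $E$ is $-a(E)\log|E|+b(E)$, with $a,b$ smooth and $a(0)>0$. Hence the conditions on critical points and periods can always be achieved by changing the function away from the graph.

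**Proposition 7.** *There exist $f\in\mathrm{Hameo}(M,\omega)$, a finite connected graph $\mathcal G\subset M$ with smooth edges, and finitely many disjoint open symplectic discs in $M\setminus\mathcal G$ with frontier in $\mathcal G$, such that:*

- *$f$ preserves each vertex, edge and disc;*
- *on the closure of each disc, $f$ is the time-one map of a checkerboard function on one of its regions;*
- *every periodic point of $f$ is a vertex or lies in one of the discs.*

### 3.1 From an invariant skeleton to a single periodic point

Let $f$ be given by Proposition 7, and let $D$ be one of the discs. We first remove the periodic points of $D$ by conjugations that do not preserve area.

**Lemma 8.** *There is a path $u_t$, $t\geq0$, of compactly supported homeomorphisms of $D$, with $u_0=\mathrm{id}$, such that $u_tfu_t^{-1}$ converges uniformly on $\overline D$ to a homeomorphism $f_D$ with no periodic point in $D$.*

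*Proof.* Label the closed orbits by $r\in(0,1)$, starting from the centre, and let $\Pi(r)$ be the period. Let $I$ be an arc from the centre to a vertex $v$ that crosses each closed orbit once. Choose a continuous function $a$ on the punctured disc, with values in $[0,\infty]$, such that:

- $a$ is infinite exactly on $I$;
- its integral along each orbit diverges on both sides of $I$;
- the closure of its support meets the frontier of $D$ only at $v$.

Choose homeomorphisms $\psi_t$ of $[0,1)$, equal to the identity near $1$, with $\psi_0=\mathrm{id}$, $\psi_t(r)\geq r$, and $\psi_t(r)\to1$ for $r>0$. Slow the flow by the factor $1+\min(a,\lambda_t(r))$, where $\lambda_t(r)\geq0$ is determined by asking the orbit $r$ to have period $\Pi(\psi_t(r))$. The slowed flow is conjugate to the original one by a compactly supported homeomorphism, which preserves $I$ and takes the orbit $\psi_t(r)$ to the orbit $r$.

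As $t\to\infty$, we have $\lambda_t\to\infty$ locally uniformly. So the time-one maps converge to that of the flow slowed by $1+a$. The convergence is uniform on $\overline D$: a unit-time trajectory starting near the centre stays there, and one starting near the frontier either misses the support of $a$ or stays near $v$. The periodic points of the limit in $D$ are the points of $I$.

Retract $I$ onto $v$ by Lemma 5, using a path $h_t$. Composing $h_t$ with the previous conjugacies, run sufficiently fast, gives $u_t$. $\square$

Such conjugations can be imitated symplectically in $M$.

**Lemma 9.** *Let $e:D\to M$ be a symplectic embedding, $\Delta\subset D$ a closed rectangle in Darboux coordinates $(x,y)$, and $v$ a homeomorphism supported in its interior. Then $ev$ is a uniform limit of embeddings $ge$, where $g$ is the end of a Hamiltonian isotopy of arbitrarily small length, supported arbitrarily near $e(\Delta)$ and fixing $e(D\setminus\Delta)$.*

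*Proof.* The set of $v$ having this property for every $e$ is closed under composition and uniform limits. Compactly supported diffeomorphisms of $\Delta$ are dense among the homeomorphisms, and are isotopic to the identity. A $C^1$-small one is a product of a map preserving $y$ and a map preserving $x$. So it suffices to treat $v(x,y)=(x+A(x,y),y)$. Separating positive and negative parts, we may assume $A\geq0$, the other sign being symmetric.

Approximate $A$ by $a^2$, with $a$ smooth and compactly supported. Extend $e$ to a symplectic embedding of $\Delta\times B$, with $B$ a small ball in $\mathbb C^{n-1}$. For large $\nu$ put
$$e_t(x,y)=\Big(x+t^2a^2,\ y,\ t\sqrt{2/\nu}\;a\,e^{-i\nu y},\ 0,\dots,0\Big).$$
These are embeddings. Write the first normal coordinate as $\sqrt{2J}e^{i\vartheta}$ and let $\lambda=x\,dy+J\,d\vartheta$. Then $e_t^*\lambda=x\,dy$ and $\lambda(\partial_te_t)=0$, so (Z) applies. For large $\nu$, the embedding $e_1$ is close to $ev$. $\square$

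*Proof of Theorem 1.* Subdivide the path of Lemma 8 and fragment each step [EK]. We obtain a sequence $u_0=\mathrm{id}$, $u_{l+1}=u_lv_l$, with $u_lfu_l^{-1}\to f_D$. Here $v_l$ is supported inside a Darboux rectangle $\Delta_l$, and $\operatorname{diam}u_l(\Delta_l)\to0$.

Apply Lemma 5 to $A=\overline D$, with $g_l^t$ given by Lemma 9 for $h_l|_D$ and $v_l$. The supports can be taken to miss $\mathcal G$ and the other discs. The embeddings $j_l=h_lu_l^{-1}$ of $\overline D$ change at each stage by as little as we like, so we can make them converge to an embedding $j$. Then $\operatorname{diam}h_l(\Delta_l)\to0$, and $\Gamma_l$ converges to the graph of $jf_Dj^{-1}$.

By (F), the limit of $h_tfh_t^{-1}$ is a Hamiltonian homeomorphism. It equals $f$ on $\mathcal G$ and on the other discs, and all its periodic points lie in these discs or are vertices. After treating every disc, only the vertices are periodic.

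Choose a spanning tree of $\mathcal G$. Retract the edge containing a leaf onto its other end, with supports missing the rest of the tree. This removes one fixed point and creates no periodic point. After finitely many such steps, one periodic point remains. $\square$

### 3.2 Building the skeleton

We prove Proposition 7, assuming Theorem 6. Steps 1–3 construct a cell decomposition of $M$ that looks locally like a product of checkerboards. For a product of surfaces, such as the standard torus, one can take an actual product and go directly to Step 4.

**Step 1. Immersing the complement of finitely many balls.** We construct symplectic manifolds $V_0=\{\mathrm{pt}\},V_1,\dots,V_n$, not necessarily Hausdorff. The space $V_l$ is made from a Hausdorff symplectic $2l$-manifold $W_l$, a compact set $B_l\subset W_l$, and a local symplectomorphism
$$\iota_l:W_l\setminus B_l\to V_{l-1}\times\mathbb R^2$$
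that extends slightly across $\partial B_l$. It is the disjoint union of $W_l$ and $V_{l-1}\times\mathbb R^2$, with each $x\notin B_l$ identified with $\iota_l(x)$. We want $W_n=M$.

There is a product $Y$ of a complex Grassmannian and complex projective spaces, with a rank $n$ bundle $\xi$ and a class $y\in H^2(Y;\mathbb R)$, such that $(TM,[\omega])$ is pulled back from $(\xi,y)$. The space $Y$ has only even-dimensional cells. For $l<n$ we build $V_l$ together with a map $m_l:Y^{2l}\to V_l$ from the $2l$-skeleton, such that
$$m_l^*TV_l\oplus\mathbb C^{n-l}\cong\xi,\qquad m_l^*[\omega]=y .$$

Let $W_l$ have one ball for each $2l$-cell. Since $U(n)/U(l)$ is $2l$-connected, a trivialization of $\xi$ over the cell induces a trivialization of the pull-back of $T(V_{l-1}\times\mathbb R^2)$ over its boundary. As $H^2(S^{2l-1})=0$, Lemma 4 gives $\iota_l$ on a collar of the ball, in the formal class defined by the attaching map and this trivialization. So $m_{l-1}$ and the bundle isomorphism extend over the cell.

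For $l=1$, we obtain $m_1^*[\omega]=y$ by choosing $\iota_1$ along an immersed plane curve with the required rotation number and signed area. For $l>1$ this identity is automatic.

Finally, the $(2n-1)$-skeleton of a triangulation of $M$ can be mapped into $Y^{2n-2}$. Lemma 4 gives $\iota_n$ on a neighborhood of it.

**Step 2. Making the balls small.** For $l=n,n-1,\dots,1$ in turn, we arrange that $B_l$ is a finite union of disjoint balls $\{|\zeta|\leq5\}$, in smooth coordinates $\zeta$, and that $\iota_l$ extends to the complement of the *cores* $\{|\zeta|\leq1\}$.

For $l=n$, take one ball inside each top simplex. For $l<n$, triangulate the old balls as finely as we wish. A punctured ball retracts onto its collar, so the relative form of Lemma 4 extends $\iota_l$ over a neighborhood of the $(2l-1)$-skeleton. Again take one ball inside each top simplex. The old $V_l$ maps to the new one by a local symplectomorphism, and we compose the higher maps with it.

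For $x\in W_l$ outside the cores, write $\iota_l(x)=(x_{l-1},z_l)$. Continuing as long as the $x_i$ avoid the cores, we get local symplectic coordinates
$$(x_j,z_{j+1},\dots,z_l)\in V_j\times\mathbb R^{2(l-j)}.$$
Put $\Sigma_n=M\setminus\{|\zeta|<3/2\}$, and $\Sigma_l=\{3/2\leq|\zeta|\leq5\}\subset W_l$ for $l<n$. Consider the points $x\in\Sigma_l$ such that $x_i\notin\{|\zeta|<3/2\}$ for $j<i<l$, and $x_j$ lies in the old $B_j$. They form a compact set, determined before $B_j$ is refined. Hence we can choose the new balls so small that:

**(L)** If $x$ is such a point and $x_j$ lies in a ball $\beta$ of $B_j$, then a neighborhood of $\beta\times\{(z_{j+1},\dots,z_l)\}$ lifts to $W_l$ through $x$. The lift is as small as we wish compared with the balls of higher levels.

**Step 3. The cells.** Let $H_\delta$ be a checkerboard function on $\mathbb R^2$ whose graph is a square grid of very small mesh $\delta$.

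Extend $\iota_1^*H_\delta$ from $\{|\zeta|\geq5/2\}$ over the balls of $B_1$. Multiplying by functions that vanish transversally on small circles, we make its zero set in each ball connected. We may then assume it is a checkerboard function whose new cells all lie in $\{|\zeta|<3\}$. This defines a function $H_1$ on $V_1$. The vertices, edges and regions of $H_1$ and $H_\delta$ are called *plane cells*, and we write $z_1=x_1$.

For $l=2,\dots,n$ we choose in each ball of $B_l$ an open set $c$, called a *hole*, with $\{|\zeta|\leq2\}\subset c\subset\{|\zeta|<3\}$. Suppose the holes of levels below $l$ are chosen. For $x\in\Sigma_l$, let $j<l$ be the largest index such that $x_j$ lies in a hole $c$. The *cell* of $x$ is the lift through $x$ of
$$c\times e_{j+1}\times\dots\times e_l ,$$
where $e_i$ is the plane cell containing $z_i$. We say it has *level* $j$. If there is no such $j$, the cell is the lift of $e_1\times\dots\times e_l$ and has level $0$.

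**Claim 10.** *For small $\delta$, each hole of level $l$ can be chosen homeomorphic to $\mathbb R^{2l}$, and so that it contains every cell of $\Sigma_l$ that it meets.*

*Proof.* Start with the function $r=|\zeta|$ near $\{2\leq|\zeta|\leq3\}\subset W_l$. For $j=l-1,\dots,1$, replace $r$ by $r\circ\kappa_j$. Here $\kappa_j$ is the lift, given by (L), of a smooth radial map of the balls of $B_j$ that collapses $\{|\zeta|\leq9/2\}$ to the centre and is the identity near $|\zeta|=5$. Where $x_i\in\{|\zeta|\leq4\}$ for some $j<i<l$, the function is already independent of $x_i$ and is left unchanged. Thus the new function is defined even where $x_j$ is not.

The final $r$ is close to $|\zeta|$. Wherever $x_j\in\{|\zeta|\leq4\}$, it is locally a function of $z_{j+1},\dots,z_l$ alone. Choose $a$ near $5/2$ that is a regular value of all the successive functions. Each $\kappa_j$ is the end of a smooth path of maps which are local diffeomorphisms until the last moment. So the successive hypersurfaces $\{r=a\}$ are isotopic, and the last one bounds a smooth closed ball. None of this depends on $\delta$.

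Let $c$ be the union of this ball and of all cells whose closure meets it. This set is open. The oscillation of $r$ on cells tends to zero with $\delta$, so $c$ lies close to the ball.

Let $r(x)=a$, and let $j$ be the largest index with $x_j\in\{|\zeta|\leq7/2\}$, or $j=0$ if there is none. Near $x$, the function $r$ depends only on $z_{j+1},\dots,z_l$. It therefore decreases strictly in one of the grid directions of these variables. In a neighborhood of $x$ independent of $\delta$, the cells are products of cells of $V_j$, along which $r$ is constant, with plane cells. Moving in the chosen direction cannot increase the minimum of $r$ on the closed cell, so it never leads out of $c$.

Combine these directions by a partition of unity. We get a vector field near $\{r=a\}$ along which $r$ decreases strictly, and whose forward flow preserves $c$. Thus $c$ is star-shaped with respect to the ball, and is homeomorphic to $\mathbb R^{2l}$. $\square$

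The claim makes the definition of cells consistent at the next level. Counting the holes of level $n$ as cells, we obtain a finite partition of $M$ into open cells. The closure of a cell is a union of cells, and is locally a union of faces of coordinate orthants.

Define $H_l$ on $V_l$ inductively as $H_{l-1}(x_{l-1})+H_\delta(z_l)$, cut off inside the holes. Near a cell of level $j$, the function $H=H_n$ is a sum of functions of the separate factors. Its flow is tangent to all cells and so preserves them.

**Step 4. Emptying the cells of dimension at least four.** Write each cell as $S\times e$, where $S$ is the product of its hole and its two-dimensional plane factors, and $e$ is the product of its edges and vertices. We call $\dim S$ the *rank*, and the $z_i$ occurring in $e$ the *transverse coordinates*. A *block* is the union of the cells that can be reached from one another by passing between $S\times e$ and $S\times e'$, with $e'$ a face of $e$.

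Lifting $\overline S$ identifies a block with $S\times L$, where $L$ is a compact connected union of transverse cells. It also gives an embedding $\overline S\times P\to M$, symplectic on $S\times P$, where $P$ is a thin neighborhood of $L$ in the transverse variables. Each $S\times\{y\}$ lies in a single cell. The other cells meeting $S\times P$ have higher rank, and those in $(\overline S\setminus S)\times L$ have lower rank. On the block, the flow of $H$ is a product, and its factor on $L$ has no periodic points except the vertices.

Start with $f=\phi^1_H$ and treat the blocks of rank at least $4$ in order of increasing rank. We maintain the following properties.

- The homeomorphism $f$ is the end of a continuous Hamiltonian flow preserving all cells.
- On each block, $f=f_S\times\phi^1_H|_L$.
- The factor $f_S$ has no periodic point in $S$ if the block has been treated, and is smooth and symplectic otherwise.

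Let $S\times L$ be the next block, of level $j$. Its factor $\overline S$ is a domain, and $f_S$ preserves the local components at each vertex, being isotopic to the identity. Theorem 6 gives a deformation $f_S\theta_t$. Reparametrize it by $[0,1]$ so that its Hamiltonian $F_t$ tends to $0$ as $t\to1$.

Choose a compactly supported smooth function $\tau:P\to[0,1]$ with $\tau^{-1}(1)=L$, as a product of the following factors:

- for each transverse coordinate, a function of $z_i$ equal to $1$ exactly on the checkerboard graph;
- for each $l>j$, a function of $x_l$ equal to $1$ exactly outside the holes.

Each factor is supported very near the set where it equals $1$, and is evaluated in the slice of $S\times P$ through a base point of $S$. The Hamiltonian $\tau(y)F_{t\tau(y)}(s)$ on $S\times P$ generates
$$\Theta^t(s,y)=\big(\theta_{t\tau(y)}(s),\ \phi_\tau^{\,u}(y)\big),\qquad u=t\,F_{t\tau(y)}\big(\theta_{t\tau(y)}(s)\big).$$
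Extended by the identity, this is a continuous Hamiltonian flow on $M$, as one sees by replacing $\tau$ with $(1-\varepsilon)\tau$. It equals $\theta_t\times\mathrm{id}$ on the block, and is smooth off $\overline S\times L$.

Consider another cell meeting $S\times P$, and one of its transverse coordinates $z_i$. Along this cell, each factor of $\tau$ is either independent of $z_i$ or at its maximum. So the derivative of the Hamiltonian in $z_i$ vanishes there. Hence $\Theta^t$ preserves all cells, and on any other block $S'\times L'$ it is the product of a smooth Hamiltonian isotopy of $S'$ with the identity. It is the identity on that block if $\dim S'\leq\dim S$. Replacing $f$ by $f\Theta^1$ completes the inductive step.

At the end, the periodic points lie in the vertices and in the two-dimensional cells of rank $2$, where $f$ still equals $\phi_H^1$. Let $\mathcal G$ be the union of the cells of dimension at most one. It is connected, because $M$ is connected and every cell of dimension at least two has connected frontier. This proves Proposition 7. $\square$

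### 3.3 Removing the periodic points of a domain

In this section, periodic points are understood to lie in $\Omega$ unless stated otherwise. All maps satisfy the hypothesis of Theorem 6, which is preserved by deformations.

#### 3.3.1 Statement of the two steps

A *gauge* is a metric $\rho$ inducing the topology of $Q$. A *chain* of length $N$ for $f$ is a sequence of paths $\gamma_0,\dots,\gamma_{N-1}$ in $\Omega$, its *jumps*, with $f(\gamma_i(1))=\gamma_{i+1}(0)$. Its *ends* are $\gamma_0(0)$ and $f(\gamma_{N-1}(1))$. Orbit segments are the chains with constant jumps.

A *$\rho$-chain* is a chain whose jumps have $\rho$-diameter less than $1$. Two $\rho$-chains are *homotopic* if they are joined by a path of $\rho$-chains with fixed ends.

**Definition 11.** The pair $(f,\rho)$ is *$N$-steerable* if there is a set $E$ of $\rho$-chains of length $N$ such that:

- **(S1)** $E$ contains all orbit segments of length $N$;
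- **(S2)** elements of $E$ with the same ends are homotopic;
- **(S3)** the map $E\to\Omega\times\Omega$ taking a chain to its ends has a continuous local section near every point.

Given two elements of $E$ and a path joining their ends, (S2) and (S3) give a path of $\rho$-chains between them whose ends follow that path, with finitely many pauses. By inserting further pauses, several such motions can be run simultaneously. If $Q$ has $\rho$-diameter less than $1$, every map is $1$-steerable, since $\Omega$ is simply connected.

In the next two propositions, the deformations can be given arbitrarily small length.

**Proposition 12 (Removal).** *Let $(f,\rho)$ be $N$-steerable. Assume that $f$ has no periodic point of period less than $50N$, or that $\operatorname{diam}_\rho Q<1$. For every $K$ there is a deformation of $\rho$-size at most $20$ to a map $g$, without periodic points of period at most $K$, such that $(g,\rho/40)$ is $50N$-steerable.*

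**Proposition 13 (Refinement).** *For all $N,k$ there exist $N',K$ with the following property. Let $(f,\rho)$ be $N$-steerable, without periodic points of period at most $K$. Let $A\subset\Omega$ be compact and $\varepsilon>0$. Then there are a deformation of $\rho$-size at most $3$ to a map $g$, without periodic points of period at most $50N'$, and a gauge $\rho'\geq80\rho$, such that $(g,\rho')$ is $N'$-steerable and:*

*(i) if $\rho'(x,x')\leq300$, then $d(x,x')<\varepsilon$ and $d(gx,gx')<\varepsilon$;*

*(ii) there is no sequence $x_0,\dots,x_r=x_0$ in $Q$, with $x_0\in A$ and $1\leq r\leq k$, such that $\rho'(x_i,g^{-1}x_{i+1})\leq300$ for all $i$.*

*Proof of Theorem 6.* Start with a gauge of diameter less than $1$ and apply the two propositions alternately. In Proposition 12, take the $K$ that the next application of Proposition 13 requires. In the $i$-th application of Proposition 13, take $k=i$, $\varepsilon=2^{-i}$ and $A=A_i$, where the $A_i$ exhaust $\Omega$. Let $(f_i,\rho_i)$ be its result.

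We have $\rho_{i+1}\geq2\rho_i$, and the deformation from $f_i$ to $f_{i+1}$ has $\rho_i$-size at most $20+120$. So for all $j>i$, the homeomorphism $f_i^{-1}f_j$ moves points by at most $280$ in $\rho_i$. By (i), the $f_j$ and their inverses converge uniformly, and the deformations can be concatenated. By (ii), the limit has no periodic point of period at most $i$ in $A_i$, for any $i$. $\square$

#### 3.3.2 Turning chains into orbits

A chain of length $w$ is encoded by a path $c:[0,w]\to\Omega$, its $i$-th jump being $f^i\circ c|_{[i,i+1]}$. A *sheet* is a map $C:G\times[0,w]\to\Omega$ such that each $C(s,\cdot)$ encodes a $\rho$-chain. We need two types.

**(I)** $G$ is a finite graph.

**(II)** $G$ is a disjoint union of half-lines $[0,\infty)$, each associated with a different periodic orbit. For the orbit of $x$, of period $k\geq w$, there is a diffeomorphism $\varphi$ of the half-line, with $\varphi(s)>s$ for $s>0$, such that
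$$f^kC(s,w)=C(\varphi(s),0).$$
For $s\leq1$ we have $C(s,t)=u(s)$, where $u$ parametrizes an unstable curve of $f^k$ issuing from $u(0)=x$. The map $C$ is proper, and the diameters of the jumps tend to zero at infinity in $G$.

Fix a time horizon $T\geq w$, at least as large as the periods in (II). Assume the periodic points of period at most $10T$ form a closed discrete subset of $\Omega$.

A *piece* is a curve $f^{-\tau}C(s,[0,w])$ with $|\tau|\leq2T$. In type (II), the pieces with indices $(s,\tau)$ and $(\varphi(s),\tau+k)$ share an end. A *thread* is a maximal union of pieces linked in this way. In type (I), it is a single piece.

Perturb $C$, keeping the above conditions, to be piecewise smooth and generic. In type (II), we first make it an embedding near the part prescribed by $u$, except where it is constant in $t$. Call an equality $f^jC(z)=C(z')$, with $|j|\leq4T$, a *coincidence* if it is not forced by the definitions. We obtain:

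**(G)** No coincidence has $z$ over a vertex of $G$, or on a curve $G\times\{i\}$ with $i$ an integer. Each thread meets at most one other thread. The pairs of intersecting jumps form a locally finite set, and in type (I) there are finitely many coincidences.

This follows from multijet transversality. The sheet avoids the periodic points of period at most $10T$, except at $s=0$, so the points $z,z'$ can be perturbed independently. A coincidence is a system of at least $4$ equations in $4$ unknowns. There are only $3$ unknowns if $z$ is confined to a curve, or if $z$ and $z'$ belong to the same thread. Two coincidences involving one thread impose at least $8$ equations on at most $7$ unknowns. In particular, each jump meets at most one other jump.

Put $a_i(s)=f^iC(s,i)$ for $0\leq i\leq w$. In type (II), put also $a_i=f^{i-w}a_w$ for $w\leq i\leq k$, so that $a_k=a_0\circ\varphi$. Then $a_0,\dots,a_{k-1}$ are disjoint properly embedded *rays*.

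**Lemma 14.** *For every positive continuous function $\eta$ on $\Omega$, there is a deformation of arbitrarily small length from $f$ to a map $f\theta$ with the following properties.*

- *Each nonconstant track lies $\eta$-close to one jump, or to the union of two intersecting jumps.*
- *In type (I), there are maps $a_i'$, $\eta$-close to $a_i$, with $a_0'=a_0$ and $f\theta a_i'=a_{i+1}'$ for $i<w$.*
- *In type (II), $f\theta a_i=a_{i+1}$ for $i<k$. Moreover, $\theta$ is the identity near the periodic orbit and near the rays $a_i$ with $w\leq i<k$.*

*Proof.* Subdivide $G$ finely, so that no new vertex, and at most one parameter in each edge, carries a jump meeting another jump. For an edge $e$ and $i<w$, let $U_{e,i}$ be a thin neighborhood of the $i$-th jumps over $e$. In type (II), omit the edges in $[0,1/2]$.

The sets $U_{e,i}$ fall into a bounded number of families of pairwise disjoint sets, independently of the fineness. We use isotopies supported in these sets, one family at a time. A track then passes through a bounded number of them. This gives the first property once the subdivision is fine and the sets are thin.

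Using (Z), move each vertex of $a_i$ along its jump. Call the resulting diffeomorphism $\psi$. We want $\psi a_i$ and its target $f^{-1}a_{i+1}$ to agree near the vertices and to bound zero area, in $U_{e,i}$, over each edge.

In type (II), we arrange this successively along each half-line. Any two germs of arcs at a point differ by a local Hamiltonian isotopy. The area over an edge can be changed at will by making the next vertex run around tiny loops.

In type (I), we change the target instead, for $i=0,1,\dots$ in turn. We take $f^{-1}a'_{i+1}$ to agree with $\psi a_i'$ near the vertices, and correct the areas by inserting tiny loops in its edges.

Finally, Lemma 3 moves each arc onto its target inside $U_{e,i}$, without disturbing the other arcs or targets. In type (II) the diameters of the $U_{e,i}$ tend to zero, so these isotopies combine into a deformation. $\square$

A *broken orbit* is a sequence $(x_t)$ in which, before each application of $f$, one may move along a jump or along two intersecting jumps. As $\eta\to0$, the orbit segments of $f\theta$ with $|t|\leq T$ accumulate only on broken orbits. In type (II), properness makes each such condition depend only on the values of $\eta$ on a compact set, so one sufficiently small function $\eta$ works everywhere.

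The points $f^{-t}x_t$ move only along threads. Hence (G) gives:

**(B)** For all broken orbits through a given $x_0$ and all $|t|\leq T$, the points $f^{-t}x_t$ lie on the same set of at most two threads, or else all equal $x_0$ and lie on no thread.

Suppose a broken orbit of period $r\leq T/3$ meets a thread. Then it also meets the time translates of that thread by $r$ and $2r$. These three threads are distinct unless the thread is a periodic point, because $\varphi(s)>s$ for $s>0$. Also, $\theta$ is the identity near the periodic orbits of $f$ of period at most $T/3$. Therefore:

**(P)** For small $\eta$, the maps $f\theta$ and $f$ have the same periodic points of period at most $T/3$.

#### 3.3.3 Proof of Proposition 12

We first show that steerability survives perturbations that are large only at sparse times.

**Lemma 15.** *Let $(f,\rho)$ be $N$-steerable. There is $\delta>0$ with the following property. Let $g=f\theta$ be a map, where $\theta$ is the end of an isotopy of $(Q,\Omega)$ with tracks of $\rho$-diameter less than $R$. Let $N_1\geq5N$. Suppose every $g$-orbit segment of length $N_1$ contains $N+1$ consecutive points whose tracks have diameter less than $\delta$. Then $(g,\rho/(2R+2))$ is $N_1$-steerable.*

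*Proof.* Consider the $f$-chains of length $N_1$, with jumps of diameter less than $R+1$, that contain $N$ consecutive steps forming an element of $E$. Shrink the jumps before these steps, the last one first, keeping the initial end fixed. Treat the jumps after them symmetrically, and let the $N$ steps follow by steering. The chain becomes an orbit segment, followed by an element of $E$, followed by an orbit segment.

By (S2), its homotopy class depends only on its ends and on the position of the $N$ steps. It does not depend on the position either. Indeed, by (S1), any disjoint position can serve as well, and any two positions are disjoint from a third. So these chains satisfy (S2) and (S3).

For small $\delta$, a chain with $N+1$ consecutive jumps of diameter less than $\delta$ is homotopic to one of them: transport these jumps, by powers of $f$, to the first of these steps.

An $f$-chain becomes a $g$-chain with the same ends if we append to each jump $\gamma$ the reversed track of $\theta^{-1}\gamma(1)$. Let $E_1$ consist of the $g$-chains homotopic to transforms of the chains above. A $g$-orbit segment is homotopic to the transform of the $f$-chain formed by its tracks. By hypothesis it therefore lies in $E_1$. $\square$

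We now prove the proposition. Put $T=3K+50N$.

**Step 1. Creating unstable curves.** We make a preliminary deformation, with arbitrarily small tracks, after which the periodic points of period at most $10T$ are discrete, and each has a simple real eigenvalue greater than $1$ of strictly largest modulus. Each then has a smooth strong unstable curve.

Proceed by induction on the period $k$. A locally finite generic perturbation makes the orbits of period $k$ nondegenerate [Ro]. Let $x$ be such a point and $A=Df^k(x)$. The symplectic matrices without eigenvalue $1$ form two components, distinguished by the sign of $\det(A-I)$ [CZ]. Since $\dim\Omega\geq4$, each component contains a hyperbolic matrix with the required eigenvalue. Join $A$ to it by a path $A_t$ in that component.

Write $A^{-1}A_1$, following this path, as a product of time-one maps of small quadratic Hamiltonians. Cut these off at widely separated scales around $x$, each being uncut on the supports of the following ones. Near $x$, the modified return map sends each $z$ to $A_tz$, for some $t=t(z)$, up to an error that is an arbitrarily small multiple of $|z|$. So it has no new fixed point. (Compare [JY, Lemma 2.3].)

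The orbit is now hyperbolic, hence isolated among periodic orbits of bounded period. Orbits of higher period may have appeared; they are treated at later stages. If the perturbations are small enough, no orbit of smaller period appears.

We again call the result $f$. By Lemma 15, $(f,\rho/4)$ is $5N$-steerable. Put $w=5N+1$. If $\operatorname{diam}_\rho Q<1$, put $w=1$ instead.

**Step 2. Paths of closed chains.** For each orbit of period $k\leq K$, we find a path of closed $\rho/4$-chains of length $k$. It starts at the orbit, converges to an orbit in $\partial Q$, and has constant jumps after the first $w$ steps.

Let $y\in\partial Q$ satisfy $f^ky=y$. Suppose $z\in\Omega$ is close to $y$ and is joined to $f^{-k}z$ by a path $\lambda$ in $\Omega$, inside a small conical neighborhood of $y$. This defines a closed chain whose only nonconstant jump is $f^{w-1}\lambda$, at the $w$-th step. Move $z$ radially to $y$, extending $\lambda$ at both ends and compressing it radially, using (D2). The closed chain converges to the orbit of $y$.

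The orbits of period $k$ accumulate only at such points $y$. So all but finitely many are treated in this way, with $z$ on the orbit and with cones whose diameters tend to zero.

For a remaining orbit, through $x$, take $y=p$ and $z$ in the invariant local component. Join the constant jump at $f^{w-1}x$ to $f^{w-1}\lambda$ by a path of small jumps. Complete these to closed chains by steering in the first $5N$ steps. If $w=1$, simple connectivity gives the required path directly.

**Step 3. Invariant rays.** Encode these chains by paths $C(s,\cdot)$, so that $f^kC(s,w)=C(s,0)$. Choose $\varphi$ very close to the identity, and insert a short initial piece of unstable curve. A small modification of $C$ then gives a generic sheet of type (II).

We can arrange that the segments $a_i([0,1])$ and $a_i([s,\varphi(s)])$ have diameter less than $\delta_x$. Here the numbers $\delta_x$, one for each orbit, have arbitrarily small sum.

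Apply Lemma 14 and put $\tilde f=f\theta$. The rays of each orbit are permuted by $\tilde f$. By (P), their initial points are the only periodic points of period at most $K$.

**Step 4. Retracting the rays.** Retract the closure of the rays of each orbit onto its terminal points in $\partial Q$. At each stage, slide over the next segment between the parameters $0,1,\varphi(1),\varphi^2(1),\dots$, on all $k$ rays at once.

Since $\tilde f$ permutes these segments, apart from shifting them by one along the ray, they are also small for the metric $\max\{\rho(a,b),\rho(\tilde f^{-1}a,\tilde f^{-1}b)\}$. Apply Lemma 5(1) with this metric. It shows that $\tilde f^{-1}h_t\tilde fh_t^{-1}$ moves points by at most a fixed multiple of $\delta_x$.

The supports for different orbits are disjoint and locally finite in $\Omega$. So we obtain a deformation, with arbitrarily small tracks, from $\tilde f$ to a map $g$. On $\Omega$, the map $g$ is smoothly conjugate to the restriction of $\tilde f$ to the complement of the rays. It therefore has no periodic point of period at most $K$.

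The total $\rho$-size is at most $20$. The isotopy from the identity to $f^{-1}g$ has tracks of $\rho/4$-diameter less than $4$.

**Step 5. Steerability.** There is nothing to prove if $\operatorname{diam}_\rho Q<1$. Otherwise, let $U$ be a thin closed neighborhood of the jumps. Take it to contain the support of $\theta$ in its interior and to miss the rays $a_i$ with $w\leq i<k$. Step 4 can be carried out in disjoint neighborhoods of the rays, each inside $U$ or disjoint from it. Then points outside $U$ have arbitrarily small tracks, and a $g$-orbit visits $U$ at the same times as the conjugate $\tilde f$-orbit.

Take $U$ thin and $\eta$ small. By (B), among any $50N$ consecutive times, the visits are contained in two sets, each made of $w$ consecutive times repeated with period at least $50N$. They thus occupy at most $2w$ times, in at most four intervals. Since $50N\geq7w$, there are $w$ consecutive times without a visit. Lemma 15, applied to $(f,\rho/4)$ with $R=4$, shows that $(g,\rho/40)$ is $50N$-steerable. $\square$

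#### 3.3.4 Proof of Proposition 13

Put
$$b=N+k+2,\quad m=5b,\quad R=10(m+1),\quad N'=2R,\quad T=150N',\quad K=10T.$$
Diameters are measured with $\rho$. Choose $\sigma<1/80$ so small that (i) and (ii) hold for $(f,\rho/\sigma)$. This is possible because $f$ has no periodic point of period at most $k$ in $A$. Choose $\sigma'$ so that, for $0\leq j\leq b$, the map $f^j$ takes sets of diameter at most $20\sigma'$ to sets of diameter less than $\sigma$.

**Step 1. The perturbation.** By (D1), there is a finite set of points $u$ such that every $x\in\Omega$ is joined to one of them by a path $\lambda$, with $\lambda$ and $f^{4b}\lambda$ of diameter less than $\sigma'$.

Apply (D1) to $\Omega\times\Omega$ and take the $1$-skeleton of a fine triangulation of a large compact subset. We obtain a finite graph $G$, a map $(\alpha,\beta):G\to\Omega\times\Omega$, and a set of *marked* vertices such that:

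- for each $u$, a marked vertex $v_u$ maps to $(u,f^{4b}u)$;
- every point of $\Omega\times\Omega$ is joined to a marked vertex by a path of diameter less than $\sigma'$;
- every path between marked vertices is homotopic, relative to its ends and within its $\sigma'$-neighborhood, to the image of an edge path.

By steering, and after reparametrizing the edges, there is a continuous family of $\rho$-chains of length $N$ from $f^{2b}\alpha(s)$ to $f^{N-2b}\beta(s)$, for $s\in G$. We choose it to be an orbit segment over each $v_u$. Perturb this sheet of type (I) to be generic. Let $Z$ be its image, and put
$$X=Z\cup f(Z)\cup\dots\cup f^{b-2}(Z).$$

Let $g=f\theta$ be given by Lemma 14, with $\eta$ to be chosen last. By (P), it has no periodic point of period at most $50N'$. Redefine $\alpha=f^{-2b}a_0$ and $\beta=g^{4b}\alpha$. By (G) and Lemma 14, these differ from the old maps by as little as we wish. The properties above persist with $2\sigma'$ in place of $\sigma'$, and with $v_u$ mapping near $(u,f^{4b}u)$.

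We will choose open neighborhoods $U_1\supset U_2\supset U_3$ of $X$, in this order, and then $\eta$. Call a set *$j$-free for $U_i$* if it and its first $j$ iterates under $f$ avoid $\overline{U_i}$. By (G), the sets $\alpha(G)$ and $\beta(G)$ are $b$-free for a small $U_1$.

**Step 2. The new gauge.** For small $\eta$, the support of $\theta$ and its first $k$ iterates under $g$ lie in $U_3$. Let $\rho_3$ be the pseudometric obtained from $\rho$ by collapsing $Q\setminus U_3$ to a point. Put
$$\rho'=\rho/\sigma+\Lambda\rho_3,$$
with $\Lambda$ large. Then $\rho'=\rho/\sigma$ outside $U_3$, while $\rho'$-balls of radius $300$ centred in a given compact subset of $U_3$ are as small as we wish.

Property (i) follows, since $g=f$ off the support of $\theta$. Consider a sequence as in (ii). If no $g^{-1}x_{i+1}$ lies in that support, the sequence is excluded by the choice of $\sigma$. Otherwise it is arbitrarily close to the $g$-orbit of a point of the support. This is impossible, since that compact set contains no periodic point of period at most $k$.

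It remains to prove steerability. From now on, chains are $\rho'$-chains for $g$.

**Step 3. Clear intervals.** By (B), the broken orbits through a point of $Q$ can meet $X$, at times $|t|\leq N'$, only within two intervals of length less than $b$. By compactness and (D2), we can cover $\Omega$ by finitely many connected open sets $O$ with the following property. For small $U_1$ and $\eta$, all $g$-orbits starting in $O$ avoid $\overline{U_1}$ at the times $|t|\leq N'$ outside two such intervals, which depend only on $O$. An interval $[t,t+m]$ avoiding both is called *clear* for $O$.

Since $X$ has codimension at least two, there is a compact connected graph $Z_0$ that meets every $O$, contains a point $q$ and also $f^{N'}q$, and satisfies $f^t(Z_0)\cap X=\emptyset$ for $|t|\leq N'$. We take $U_1$ so small that these iterates avoid $\overline{U_1}$.

No coincidence involves the vertex $v_u$, and its jumps are tiny. So there is a ball $O_u$ around $\alpha(v_u)$ such that, for small $U_1$ and $\eta$, both $O_u$ and $g^{4b}(O_u)$ are tiny and $b$-free for $U_1$. We may also assume $O_u$ contains a point that is $m$-free for $U_1$. This fixes $U_1$.

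**Step 4. Small jumps.** Take a fine generic triangulation of $\Omega$, whose $1$-skeleton misses $f^{-j}X$ for $0\leq j\leq m$. Push paths into this $1$-skeleton near those compact sets. For $U_2$ small enough, we find that a path whose ends are $j$-free for $U_1$, with $j=b$ or $m$, can be made $j$-free for $U_2$. The homotopy fixes the ends and is as small as was prescribed in advance.

For a path $\lambda$, let $\langle\lambda\rangle$ be the chain of length $b$ that jumps along $\lambda$ and then follows the orbit.

**Claim 16.** *For $U_3$ small enough, the following holds. If two paths are $b$-free for $U_2$ and are homotopic, relative to their ends, in a set of diameter less than $15\sigma'$, then the associated chains are homotopic.*

*Proof.* Take a much finer generic triangulation. By (G), the set $X\cap f^{-(b-1)}X$ is finite, so the $2$-skeleton misses it. After subdividing the triangles, each of them misses $X$ or misses $f^{-(b-1)}X$. The edges still miss $f^{-j}X$ for $0\leq j\leq b$.

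Near these sets, push the homotopy into the $2$-skeleton. It becomes a sequence of homotopies staying a definite distance away from them, and of passages across single triangles. Only finitely many triangles are concerned, so one $U_3$ serves for all homotopies.

If a triangle misses $X$, cross it directly with the first jump. Otherwise, first transfer the jump to the last step, by splitting $\lambda$ into $\lambda|_{[0,s]}$ at the first step and $f^{b-1}\lambda|_{[s,1]}$ at the last. Cross the image of the triangle there, and transfer the jump back. All the jumps involved avoid $U_3$ and have diameter less than $\sigma$. $\square$

**Step 5. Chains between free points.** Suppose $x$ and $f^{-b}y$ are $b$-free for $U_1$. Let $\mathcal T(x,y)$ be the set of chains of length $m$ of the following form:

1. jump along a path $\lambda$ from $x$ to $\alpha(v)$, with $v$ marked;
2. follow $g$ for $4b$ steps, arriving at $\beta(v)$;
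3. jump along a path $\mu$ to $f^{-b}y$;
4. follow $g$ for $b$ steps.

Here $\lambda$ and $\mu$ are required to be $b$-free for $U_2$ and of diameter less than $4\sigma'$. By Steps 1 and 4, $\mathcal T(x,y)$ is nonempty, and has continuous local sections in $(x,y)$.

Its elements are all homotopic. Given two of them, Step 1 provides an edge path from $v$ to $v'$ homotopic to the path formed by their jumps. Slide the middle orbit segment along this edge path, extending the two jumps, and then apply Claim 16 twice. Thus $\mathcal T$ can follow any motion of its ends through such pairs $(x,y)$.

If $x$ is $m$-free for $U_1$, its orbit segment is homotopic to an element of $\mathcal T(x,g^mx)$. Indeed, join $x$ to the $m$-free point of a suitable $O_u$ by a short path that is $m$-free for $U_2$. Continue inside $O_u$ to $\alpha(v_u)$, and call the whole path $\lambda$. The chains with jumps $\lambda|_{[0,s]}$ and the reverse of $g^{4b}\lambda|_{[0,s]}$ form the required homotopy.

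**Step 6. Steerability.** Let $x\in O$ and $y\in O'$. Choose an interval $[t,t+m]\subset[0,R]$ clear for $O$. Choose $[t',t'+m]\subset[R,N']$ whose translate by $-N'$ is clear for $O'$. Consider the chains of length $N'$ that:

1. follow the orbit of $x$ until time $t$;
2. use $\mathcal T$ to reach the orbit of $q$ at time $t+m$;
3. follow that orbit until time $t'$;
4. use $\mathcal T$ to reach the orbit that arrives at $y$ at time $N'$, and follow it.

Let $E'$ consist of all chains homotopic to these. Step 5 gives (S3).

The other two properties follow from one move. Suppose a segment of an orbit starting in $O$ lies between two $\mathcal T$-chains that occupy intervals clear for $O$. Move the starting point of that orbit within $O$ to $Z_0$, and then within $Z_0$ to $q$, letting the two $\mathcal T$-chains follow. This replaces the segment by the corresponding segment of the orbit of $q$. The same move applies to orbits ending in $O'$, with $f^{N'}q$ in place of $q$.

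Let $t_1+m\leq t_2$ be two choices of $t$. In the chain built with $t_2$, replace the orbit segment on $[t_1,t_1+m]$ by a $\mathcal T$-chain, and apply the move. The $\mathcal T$-chain on $[t_2,t_2+m]$ then joins two points of the orbit of $q$, so it is homotopic to the orbit segment. We have reached the chain built with $t_1$.

By the choice of $R$, any four intervals of length at most $m$ leave an interval of length $m$ uncovered in $[0,R]$. So any two choices of $t$ can be compared through a third, and any two sets $O$ have a common clear interval. The homotopy class is therefore independent of $t$ and $O$, and likewise of $t'$ and $O'$. This is (S2).

Finally, take an orbit segment from $x\in O$ to $y\in O'$. Choose $t$ as above, and choose $t'$ so that $[t',t'+m]$ is also clear for $O$. Insert $\mathcal T$-chains in both intervals and apply the move. The segment is thus homotopic to an element of $E'$, which is (S1).

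This proves Proposition 13, and with it Theorem 6 and Theorem 1. $\square$
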